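\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nil}{\mathrm{Nil}}
\newcommand{\SL}{\widetilde{\mathrm{SL}_2(\mathbb{R})}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}

\title{Curvature obstructions to closed convex hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find an algebraic condition on the curvature tensor that must hold if small finite sets have closed convex hulls. It follows that a Riemannian manifold of dimension at least three in which all triples of points have closed convex hulls has constant curvature. This is the sharp form of a conjecture of Berger, proposed by Lytchak and Petrunin. For real analytic metrics we obtain a complete local answer: three nearby points, not on one geodesic, have a closed convex hull if and only if they span a totally geodesic surface.
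\end{abstract}

\maketitle

\section{Introduction}

Berger \cite[Note 6.1.3.1]{Berger} asked what the convex hull of three points in a Riemannian manifold looks like. Here a set is \emph{convex} if it contains every minimizing geodesic between two of its points, and $\conv Q$ is the smallest convex set containing $Q$. On a surface, or in constant curvature, three nearby points span a closed triangle. In general the hull is built by adding geodesics over and over, and nothing forces the process to stop. Berger expected that in most manifolds the result is not closed, and he suggested $\CP^2$ as a first test case.

Lytchak and Petrunin \cite{LP} confirmed this expectation for generic metrics in dimension at least three. A related genericity theorem, for totally geodesic submanifolds, is due to Murphy and Wilhelm \cite{MW}. The argument of \cite{LP} needs the Jacobi operators along geodesics to have no common invariant subspaces. It therefore does not apply to symmetric spaces, where such subspaces exist along every geodesic. The following stronger statement was left open there, and we know of no later progress on it.

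\begin{conj}[\cite{LP}]\label{conj}
If $\dim M\ge3$ and every three-point subset of $M$ has a compact convex hull, then $M$ has constant curvature.
\end{conj}

Throughout, $(M,g)$ is smooth, connected and of dimension $n\ge3$. We prove the conjecture in a local form.

\begin{thm}\label{main}
$M$ has constant sectional curvature if and only if every point has a neighbourhood in which any three points have a closed convex hull.
\end{thm}

Our strategy comes from the work of Angulo-Ardoy, Faraco, Guijarro and Ruiz on limiting Carleman weights \cite{AFGR}. They replace a property that is hard to test by a necessary algebraic condition at a single point, namely that the Weyl operator preserves a subspace of simple bivectors. That condition can be checked on homogeneous examples, and it fails outside a thin semialgebraic set. For convex hulls the corresponding condition is the following classical one.

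\begin{defn}
A plane $\Pi\subset T_pM$ is \emph{curvature invariant} if $R(\Pi,\Pi)\Pi\subset\Pi$. Equivalently, the curvature operator sends $\Lambda^2\Pi$ into $\Lambda^2\Pi\oplus\Lambda^2\Pi^\perp$.
\end{defn}

When $n=3$ this says that $\Lambda^2\Pi$ is spanned by an eigenvector of the curvature operator, or that the normal to $\Pi$ is an eigenvector of the Ricci tensor.

\begin{thm}\label{obstruction}
Let $P$ be the Euclidean convex hull of $q_1,\dots,q_k\in T_pM$. Assume that some two-dimensional face of $P$, possibly $P$ itself, is parallel to a plane that is not curvature invariant. Then there is $\eps_0>0$ such that
\[
\conv\{\exp_p(\eps q_1'),\dots,\exp_p(\eps q_k')\}
\]
is not closed whenever $0<\eps<\eps_0$ and $|q_i'-q_i|<\eps_0$ for all $i$.
\end{thm}

The number $\eps_0$ degenerates for thin triangles and for planes that are almost invariant. For analytic metrics we can handle all small triples at once. Call three nearby points $p_0,p_1,p_2$ \emph{noncollinear} if $\exp_{p_0}^{-1}p_1$ and $\exp_{p_0}^{-1}p_2$ span a plane $\Pi$. We say that they \emph{span a totally geodesic surface} if $\exp_{p_0}\Pi$ is totally geodesic near $p_0$.

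\begin{thm}\label{analytic}
Let $(M,g)$ be real analytic. Every point has a neighbourhood in which three noncollinear points have a closed convex hull if and only if they span a totally geodesic surface.
\end{thm}

In Section \ref{examples} we apply this to Berger's example. Three nearby noncollinear points of $\CP^2$ have a closed hull exactly when they lie on a complex line or on a totally geodesic real projective plane. We also treat the model geometries in dimension three.

\begin{thm}\label{thurston}
Consider sufficiently small noncollinear triples in the eight Thurston geometries. Their convex hulls are always closed in $\mathbb E^3$, $\mathbb S^3$ and $\mathbb H^3$, and never closed in $\nil$ and $\SL$. Both cases occur in the remaining three geometries.
\end{thm}

The last section shows that closed hulls are rare for each fixed metric of nonconstant curvature.

\begin{thm}\label{size}
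Assume that the sectional curvatures at $p$ are not all equal, and let $k\ge3$. The proportion, in outer measure, of $k$-tuples in $B(p,\eps)^k$ with closed convex hull tends to $0$ as $\eps\to0$.
\end{thm}

\begin{rem}
The behaviour of tangent cones along a geodesic (Lemma \ref{cone}) is essentially the key observation of \cite{LP}; we include a proof of the version we need. To exploit it we touch the hull with saddle-shaped test functions, in the spirit of viscosity solutions, which lets us prescribe the direction of a geodesic in its boundary. We do not decide whether Theorem \ref{analytic} holds for smooth metrics, and we make no claim about large triples.
\end{rem}

\section{Convex sets and curvature}

We use $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and write $R_v=R(\cdot,v)v$. The Jacobi equation is then $J''+R_{\gamma'}J=0$.

We work inside a \emph{convex ball} $U$. This means that any two points of $U$ are joined by exactly one geodesic in $U$, which is the unique minimizing geodesic between them and depends smoothly on its endpoints. By Whitehead's theorem all small balls are of this kind.

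If $Q\subset U$, then
\begin{equation}\label{nonextreme}
\begin{gathered}
\text{every }y\in\conv Q\setminus Q\text{ is an interior point}\\
\text{of a nonconstant geodesic contained in }\conv Q.
\end{gathered}
\end{equation}
Indeed, otherwise $\conv Q\setminus\{y\}$ would be a convex set containing $Q$.

\subsection{Tangent cones}
For a convex set $C\subset U$ and $y\in C$, let $K_y$ be the closure of $\{t\exp_y^{-1}y':t\ge0,\ y'\in C\}$. It contains the initial velocity of every smooth curve in $C$ starting at $y$. If $\varphi$ is smooth and $\varphi|_C$ has a local maximum at $y$, then $d\varphi\le0$ on $K_y$.

\begin{lem}\label{cone}
Let $\gamma:(-h_0,h_0)\to C$ be a geodesic with $\gamma(0)=y$ and $\gamma'(0)=v$. Then $e^{sR_v}K_y\subset K_y$ for all $s\ge0$.
\end{lem}

\begin{proof}
Identify the tangent spaces along $\gamma$ by parallel transport and put $K_t=K_{\gamma(t)}$.

Let $J$ be a Jacobi field with $J(t_0)\in K_{t_0}$ and $J(t_1)\in K_{t_1}$. We claim that $J(t)\in K_t$ for $t$ between $t_0$ and $t_1$. Since $J$ depends linearly on its end values, we may assume that these are nonnegative multiples of vectors $\exp^{-1}y'$ with $y'\in C$. The points $\exp(\sigma J(t_i))$ then lie in $C$ for small $\sigma\ge0$, and so do the geodesics joining them. The variation field of these geodesics is $J$, which proves the claim.

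Let $W\in K_t$. The Jacobi field with $J(t)=2W$ and $J(t+2h)=0$ satisfies $J(t+h)=W+O(h^2)|W|$, and this vector lies in $K_{t+h}$. Repeat this step $(t'-t)/h$ times and let $h\to0$. We get $W\in K_{t'}$, for $t'$ on either side of $t$. Hence $K_t=K_y$ for all $t$.

Finally, let $T_hW=J(0)$, where $J(h)=J(-h)=W$. Then $T_hK_y\subset K_y$, and
\[
T_h=I+\tfrac12h^2R_v+O(h^3).
\]
The powers $T_h^{\lfloor 2s/h^2\rfloor}$ converge to $e^{sR_v}$ as $h\to0$.
\end{proof}

\subsection{Limits of closed hulls}
Write points of $\R^n=\R^2\times\R^{n-2}$ as $Y=(x,z)$ and vectors as $V=(V_x,V_z)$. Let $A$ be a polynomial map from $\R^2$ to the symmetric bilinear forms on $\R^2$ with values in $\R^{n-2}$. We allow $A=0$. Let $\nabla^A$ be the torsion-free connection whose geodesics solve
\[
x''=0,\qquad z''=A_x(x',x').
\]
Any two points are joined by exactly one geodesic defined on $[0,1]$, and no nonconstant geodesic ray is bounded. The Hessian and the curvature of $\nabla^A$ are
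\begin{align}
\Hess\varphi(V,V)&=D^2\varphi(V,V)+\partial_z\varphi\cdot A_x(V_x,V_x),\label{hess}\\
R_VW&=\bigl(0,\,-\det(W_x,V_x)\,L_x(V_x)\bigr),\label{curv}
\end{align}
where $L_x(v)=\sum_k(\partial_1A_{2k}-\partial_2A_{1k})v^k$.

\begin{lem}\label{limit}
Let $F_j$ be diffeomorphisms from Euclidean balls exhausting $\R^n$ onto open subsets of a convex ball $U$. Assume the following.
\begin{itemize}
\item In these charts, the Christoffel symbols of $g$ converge locally uniformly to those of $\nabla^A$.
\item For some numbers $\tau_j>0$, the curvature tensors $R_j$ in these charts satisfy $\tau_j^{-1}R_j\to\mathcal R$ locally uniformly.
\item $Q_j\to Q$ are $k$-tuples in $\R^n$, and each $\conv F_j(Q_j)$ is closed.
\end{itemize}
Then there is a compact set $C\supset Q$ in $\R^n$ with these properties.
\begin{enumerate}
\item[(a)] $C$ contains the $\nabla^A$-geodesic between any two of its points.
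\item[(b)] Let $\varphi$ be smooth and let $\varphi|_C$ have a local maximum at $Y\notin Q$. Then there is $V\ne0$ such that
\[
\Hess\varphi(V,V)\le0,\qquad d\varphi_Y\bigl(e^{s\mathcal R_V}W\bigr)\le0
\]
for all $s\ge0$ and all initial velocities $W$ of $\nabla^A$-geodesics from $Y$ to points of $C$.
\item[(c)] The projection of $C$ to $\R^2$ is the Euclidean convex hull of the projection of $Q$. If $A=0$, then $C$ is the Euclidean convex hull of $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $c$ with $|q|^2<c$ for all $q\in Q$. For $N\ge1$ put $\varphi_0=|z|^2+N|x|^2$ and $D=\{\varphi_0\le cN\}$. On $D$ we have $|x|\le\sqrt c$ and $|z|\le\sqrt{cN}$. By \eqref{hess} we can therefore fix $N$ so that $\Hess\varphi_0$ is positive definite on $D$. For large $j$ the same holds near $D$ for the connection of $g$ in the chart $F_j$.

Consider the pairs of points of $F_j(D)$ whose minimizing geodesic lies in $F_j(D)$. They form a nonempty closed subset of $F_j(D)\times F_j(D)$, which is also open because $\varphi_0$ is convex near $D$. Hence $F_j(D)$ is convex. So $\conv F_j(Q_j)=F_j(C_j)$ for a compact set $C_j\subset D$. Passing to a subsequence, $C_j\to C$ in the Hausdorff distance.

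Geodesics $[0,1]\to C_j$ have uniformly bounded Euclidean speed. Otherwise, reparametrizing them from a point of maximal speed would produce in the limit a bounded nonconstant ray of $\nabla^A$. So if their endpoints converge, they converge in $C^1$ to a geodesic of $\nabla^A$. This gives (a).

For (b), subtract $|\cdot-Y|^4$ from $\varphi$ to make the maximum strict. Then $\varphi|_{C_j}$ has local maxima at points $Y_j\to Y$, and $Y_j\notin Q_j$ for large $j$. By \eqref{nonextreme}, $Y_j$ is interior to a geodesic in $C_j$. Let $V_j$ be its velocity at $Y_j$, normalized to Euclidean length one. Along a subsequence, $V_j\to V$. The second derivative of $\varphi$ along the geodesic is nonpositive at $Y_j$, so $\Hess\varphi(V,V)\le0$.

Each $W$ in the statement is a limit of vectors $W_j\in K_{Y_j}$. Lemma \ref{cone}, with $s/\tau_j$ in place of $s$, gives
\[
d\varphi_{Y_j}\bigl(e^{s\tau_j^{-1}(R_j)_{V_j}}W_j\bigr)\le0,
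\]
and we let $j\to\infty$.

By (b), a function with positive definite Hessian on $C$ attains its maximum over $C$ on $Q$. Apply this to $\lambda+\sigma\varphi_0$ and let $\sigma\downarrow0$. Here $\lambda$ is a linear function of $x$, or any linear function if $A=0$. This gives one inclusion in (c), and (a) gives the other.
\end{proof}

\section{Proof of Theorem \ref{obstruction}}

Suppose that there are $\eps_j\to0$ and $Q_j\to Q=(q_1,\dots,q_k)$ such that $\conv\exp_p(\eps_jQ_j)$ is closed. We show that every two-dimensional face of $P$ is parallel to a curvature invariant plane.

Identify $T_pM$ with $\R^n$ and let $F_j(Y)=\exp_p(\eps_jY)$. Lemma \ref{limit} applies with $A=0$, $\tau_j=\eps_j^2$ and $\mathcal R$ equal to the curvature tensor $R$ at $p$. It gives $C=P$.

Let $E$ be an edge of $P$ with unit direction $e$. Take a point $Y_0\notin Q$ in the relative interior of $E$, and denote by $Y^\perp$ the component of $Y$ orthogonal to $e$. Let $\xi$ be a linear form whose set of maximum points in $P$ is exactly $E$. There is $c>0$ with
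\[
\xi(Y-Y_0)\le-c\,|(Y-Y_0)^\perp|\qquad\text{for }Y\in P,
\]
because this holds at the vertices and extends by convexity. So for every $N$ the function
\[
\varphi(Y)=\xi(Y-Y_0)+N|(Y-Y_0)^\perp|^2-\langle Y-Y_0,e\rangle^2
\]
has a local maximum on $P$ at $Y_0$, with $d\varphi_{Y_0}=\xi$.

The vector $V$ given by Lemma \ref{limit}(b) may be taken of unit length. It satisfies $N|V^\perp|^2\le1$, so it approaches $\pm e$ as $N\to\infty$. We obtain
\begin{equation}\label{edge}
\xi\bigl(e^{sR_e}W\bigr)\le0\qquad\text{for all }s\ge0,\ W\in P-Y_0 .
\end{equation}
By continuity, \eqref{edge} holds for every linear form $\xi$ that is maximized on $P$ at all points of $E$.

Now let $G$ be a two-dimensional face of $P$, parallel to the plane $\Pi$ with basis $f_1,f_2$. Let $\xi$ be maximized on $P$ at all points of $G$, so that $\xi|_\Pi=0$. Let $e_1,\dots,e_m$ be the edge vectors of $G$, oriented cyclically. For each $i$ choose a vector $W_i$ from a point $Y_0$ of the $i$-th edge to an interior point of $G$.

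Since $\xi(W_i)=0$, differentiating \eqref{edge} at $s=0$ gives
\[
0\ge\xi\bigl(R(W_i,e_i)e_i\bigr)=\det(W_i,e_i)\;\xi\bigl(R(f_1,f_2)e_i\bigr),
\]
where determinants are taken in the basis $f_1,f_2$. These determinants are nonzero and all have the same sign. On the other hand $\sum e_i=0$. Hence $\xi(R(f_1,f_2)e_i)=0$ for all $i$.

The vectors $e_i$ span $\Pi$, and the forms $\xi$ under consideration span the annihilator of $\Pi$. Therefore $R(f_1,f_2)\Pi\subset\Pi$. \qed

\begin{proof}[Proof of Theorem \ref{main}]
In constant curvature there are local coordinates in which geodesics are straight lines. Small hulls are then Euclidean hulls, which are closed.

Conversely, assume that small triples have closed hulls. By Theorem \ref{obstruction} every tangent plane is curvature invariant. The rest is Cartan's classical argument. If $v$ is a unit vector and $w\perp v$, then $R_vw$ lies in the span of $v,w$ and is orthogonal to $v$. So every $w\perp v$ is an eigenvector of $R_v$, and $R_v=\kappa(v)I$ on $v^\perp$. Clearly $\kappa(v)=\kappa(w)$ for orthonormal $v,w$. As $n\ge3$, any two unit vectors have a common perpendicular, so $\kappa$ depends only on the base point. Schur's lemma shows that it is constant.
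\end{proof}

Compact sets are closed, so Conjecture \ref{conj} follows.

\section{Examples of triples without closed convex hull}\label{examples}

The metrics in this section are analytic, so Theorem \ref{analytic}, proved in the next section, applies to them. We use the standard fact that the tangent planes of a totally geodesic surface are curvature invariant.

\subsection{Complex projective space}
For the Fubini--Study metric on $\CP^m$, $m\ge2$, and orthonormal vectors $v,w$, we have
\[
R_vw=w+3\langle w,Jv\rangle Jv .
\]
So a curvature invariant plane is either complex or totally real. Such planes are tangent to a complex line or to a totally geodesic $\mathbb{RP}^2$, respectively. A small noncollinear triple thus has a closed hull exactly when it lies on one of these surfaces. The same argument works in complex hyperbolic space, where the curvature tensor has the opposite sign.

\subsection{Positive definite matrices}
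Give the positive definite $2\times2$ matrices their invariant metric. At the identity, $\exp$ is the matrix exponential and $R(X,Y)Z$ is a nonzero constant times $[[X,Y],Z]$. For
\[
X=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad Y=\begin{pmatrix}0&1\\1&0\end{pmatrix},
\]
the matrix $[[X,Y],Y]=\operatorname{diag}(2,-2)$ is not in the span of $X$ and $Y$. Hence $\{I,e^{\eps X},e^{\eps Y}\}$ has a nonclosed convex hull for all small $\eps>0$.

\subsection{The Thurston geometries}
\begin{proof}[Proof of Theorem \ref{thurston}]
The three space forms are covered by Theorem \ref{main}. The spaces $\mathbb S^2\times\R$, $\mathbb H^2\times\R$ and $\mathrm{Sol}$ have nonconstant curvature. They also contain totally geodesic surfaces, namely the fixed sets of reflections. So both cases occur in them.

The spaces $\nil$ and $\SL$ carry a unit Killing field $\zeta$ with $\nabla_X\zeta=\tau X\times\zeta$, where $\tau\neq0$. The Ricci tensor has exactly two eigenspaces, $\R\zeta$ and $\zeta^\perp$; see \cite{Daniel}. The normal of a connected totally geodesic surface would have to lie in one of them.

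It cannot be $\pm\zeta$, since $\zeta^\perp$ is nowhere integrable. If it lies in $\zeta^\perp$, then $\zeta$ is tangent to the surface. For a unit tangent vector $X\perp\zeta$, the vector $\nabla_X\zeta$ is then normal and nonzero, a contradiction.

So these two spaces have no totally geodesic surfaces, and Theorem \ref{analytic} applies. By homogeneity the size of the neighbourhood is uniform.
\end{proof}

\section{The real analytic case}

One direction of Theorem \ref{analytic} is standard. Suppose that $\exp_{p_0}\Pi$ is totally geodesic near $p_0$. By analyticity, its part $S$ in a convex ball centred at $p_0$ is totally geodesic, and hence convex. Each geodesic chord divides the surface $S$ into two convex halves. The triangle $p_0p_1p_2$ is the intersection of three closed halves, and it is swept out by the geodesics from $p_0$ to the opposite side. So it equals the convex hull, which is therefore compact.

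For the other direction we argue by contradiction. Suppose that there is a sequence of noncollinear triples converging to $p$ which have closed hulls and do not span totally geodesic surfaces. We will rescale them so that the hulls converge to a body lying over a plane triangle. We then show that the top and the bottom of this body cannot both exist.

\subsection{Rescaling}
The following compactness statement is the only use of analyticity in this direction. It is the usual argument with the Bautin ideal; compare \cite{FY}.

\begin{lem}\label{bautin}
Let $\Phi(\mu,x)$ be a vector valued real analytic function near $(\mu_0,0)\in\R^d\times\R^2$. Let $\mu_j\to\mu_0$ and $\eps_j\downarrow0$, with $\Phi(\mu_j,\cdot)\not\equiv0$. Then a subsequence of
\[
\Phi(\mu_j,\eps_jx)\Big/\sup_{|x'|\le1}|\Phi(\mu_j,\eps_jx')|
\]
converges in $C^1_{\mathrm{loc}}(\R^2)$ to a nonzero polynomial.
\end{lem}

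\begin{proof}
Write $\Phi=\sum c_\beta(\mu)x^\beta$. Rings of analytic germs are Noetherian. So the ideal generated by the components of all the $c_\beta$ is generated by those with $|\beta|\le N$, for some $N$. By Krull's intersection theorem, each component of $\Phi$ is a combination of these generators with coefficients analytic near $(\mu_0,0)$.

Put $m_j=\max_{|\beta|\le N}|c_\beta(\mu_j)|$, which is positive for large $j$. The $x$-derivatives of order $N+1$ of $\Phi(\mu_j,\cdot)$ are $O(m_j)$ near $0$. Hence $\Phi(\mu_j,\eps_jx)$ differs from its Taylor polynomial of degree $N$ by $O(\eps_j^{N+1}m_j)$ in $C^1$ on bounded sets. The norm of that polynomial is at least a constant times $\eps_j^Nm_j$. The lemma follows from the compactness of the unit sphere in the space of polynomials of degree at most $N$.
\end{proof}

We omit the index of the sequence where possible. Exchange $p_1$ and $p_2$ if necessary, and choose an orthonormal frame $\lambda=(e_1,\dots,e_n)$ at $p_0$ such that
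\[
\exp_{p_0}^{-1}p_1=\eps e_1,\qquad \exp_{p_0}^{-1}p_2=\eps(\theta e_1+\delta e_2),\qquad |\theta|\le1,\quad 0<\delta\le1 .
\]
Then $\eps\to0$, and we may assume that $\lambda$, $\theta$ and $\delta$ converge. The limit of $\delta$ may be $0$.

Let $\Gamma^k_{il}(X)$ be the Christoffel symbols in the normal coordinates defined by $\lambda$. They are analytic in $(\lambda,X)$. They satisfy $\Gamma(0)=0$ and $\Gamma(X)(X,X)=0$; in particular $\Gamma^k_{11}$ vanishes on the $X_1$-axis.

Put $d_1=\eps$ and $d_2=\eps\delta$. For $i,l\le2$ and $k\ge3$ define
\[
B^k_{il}(x)=-\frac{d_id_l}{d_2}\,\Gamma^k_{il}(d_1x_1,d_2x_2,0),\qquad \eta=\sup_{|x|\le1}|B(x)| .
\]
Since $\exp_{p_0}\Pi$ is not totally geodesic near $p_0$, we have $\eta>0$. The vanishing properties of $\Gamma$ give $\eta=O(\eps^2)$.

Moreover $B(x)=\eps\,\Phi(\lambda,\delta;\eps x)$, where
\[
\Phi^k_{il}(\lambda,\delta;x)=-\delta^{\,i+l-3}\,\Gamma^k_{il}(x_1,\delta x_2,0).
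\]
This is analytic also at $\delta=0$, because $\Gamma^k_{11}$ vanishes on the $X_1$-axis. By Lemma \ref{bautin} we may assume that $B/\eta$ converges in $C^1_{\mathrm{loc}}$ to a polynomial $A\ne0$. It satisfies
\begin{equation}\label{radial}
A_x(x,x)=0 .
\end{equation}

Set $d_k=\eps\delta\eta$ for $k\ge3$, and use the charts $F(Y)=\exp_{p_0}(\sum d_kY_ke_k)$. Write $dY=(d_1Y_1,\dots,d_nY_n)$. The Christoffel symbols in these charts are $(d_id_l/d_k)\Gamma^k_{il}(dY)$. We estimate them in $C^1$ on bounded sets, using $d_1\ge d_2\ge d_3$.
\begin{itemize}
\item Let $k\ge3$ and $i,l\le2$. Replacing $dY$ by $(d_1x_1,d_2x_2,0)$ changes $\Gamma^k_{il}$ by $O(d_3)$. So the new symbol is $-B^k_{il}/\eta+O(\eps^2)$.
\item We have $\Gamma^2_{11}(dY)=O(d_2)$, so the corresponding new symbol is $O(\eps^2)$.
\item In all other cases $d_id_l/d_k\le\eps$ and $\Gamma^k_{il}(dY)=O(\eps)$. So the new symbol is $O(\eps^2)$.
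\end{itemize}
Thus the connections converge to $\nabla^A$ in $C^1_{\mathrm{loc}}$. Lemma \ref{limit} applies with $\tau_j=1$ and with $\mathcal R$ given by \eqref{curv}.

The triples have coordinates $z=0$ and $x=(0,0),(1,0),(\theta,1)$. So the limit set $C$ projects onto a nondegenerate triangle $\Delta\subset\R^2$, and $Q$ consists of the vertices of $\Delta$, placed at $z=0$.

\subsection{The top and the bottom of the limit}
Choose $\nu\in\R^{n-2}$ such that $b=\nu\cdot A\ne0$, and put
\[
\ell_x(v)=\nu\cdot L_x(v)=\sum_k(\partial_1b_{2k}-\partial_2b_{1k})v^k .
\]
Then $\ell\not\equiv0$. Otherwise $b$ would be the Hessian of a polynomial. By \eqref{radial} and Euler's identity that polynomial would be affine, so $b$ would vanish.

Define on $\Delta$
\[
u_\pm(x)=\max\{\pm\nu\cdot z:(x,z)\in C\},\qquad w=u_++u_-\ge0 .
\]
These functions are bounded and upper semicontinuous. From now on $D^2$ is the Euclidean Hessian and $\Delta^\circ$ is the interior of $\Delta$.

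\begin{lem}\label{heights}
The function $u=u_+$ has the following properties, and so does $u_-$ with $-b$ in place of $b$.
\begin{enumerate}
\item[(i)] Along every segment $x+tv$ in $\Delta$ we have $u''\le b(v,v)$. That is, $u$ minus a second primitive of $b(v,v)$ is concave.
\item[(ii)] If $q$ is smooth and $u-q$ has a local maximum at $x_0\in\Delta^\circ$, there is $v\ne0$ with $\ell_{x_0}(v)=0$ and $(D^2q-b)_{x_0}(v,v)\ge0$.
\end{enumerate}
Moreover, $w=0$ on $\partial\Delta$.
\end{lem}

\begin{proof}
Property (i) follows from Lemma \ref{limit}(a), since $(\nu\cdot z)''=b(x',x')$ along geodesics.

Let $u-q$ have a local maximum relative to $\Delta$ at $x_0\in\Delta$. Assume either that $x_0$ is not a vertex, or that $u(x_0)>0$. Adding $|x-x_0|^4$ to $q$, we make the maximum strict. For small $r$ and $\sigma>0$, let $Y_\sigma=(x_\sigma,z_\sigma)$ maximize
\[
\varphi=\nu\cdot z+\sigma|z|^2-q(x)
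\]
on $C\cap\{|x-x_0|\le r\}$. As $\sigma\to0$ we have $x_\sigma\to x_0$ and $\nu\cdot z_\sigma\to u(x_0)$. So for small $\sigma$ the point $Y_\sigma$ is a local maximum of $\varphi|_C$ and is not in $Q$.

Put $\nu_\sigma=\nu+2\sigma z_\sigma$. Lemma \ref{limit}(b) and \eqref{hess} give $V\ne0$ with
\[
\nu_\sigma\cdot A(V_x,V_x)-D^2q(V_x,V_x)+2\sigma|V_z|^2\le0
\]
at $x_\sigma$. In particular $V_x\ne0$, and we normalize $|V_x|=1$.

By \eqref{curv} we have $\mathcal R_V^2=0$. The second conclusion of Lemma \ref{limit}(b) therefore reads
\[
d\varphi(W)-s\det(W_x,V_x)\;\nu_\sigma\cdot L_{x_\sigma}(V_x)\le0\qquad(s\ge0).
\]
Here $W_x$ ranges over $\Delta-x_\sigma$. If $x_0\in\Delta^\circ$, the determinant takes both signs, and so $\nu_\sigma\cdot L_{x_\sigma}(V_x)=0$. Letting $\sigma\to0$ proves (ii). For the boundary points allowed above, we still obtain that
\begin{equation}\label{weak}
(D^2q-b)_{x_0}\text{ is not negative definite.}
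\end{equation}

Finally, take affine coordinates $(s,t)$ in which a given edge is $E=[0,1]\times\{0\}$ and $\Delta\subset\{t\ge0\}$. Let $h(s)$ solve $h''=b_{(s,0)}(\partial_s,\partial_s)$ with $h(0)=h(1)=0$. Suppose that $u>h$ somewhere on $E$. Then, for small $\sigma>0$, the function $u-h-\sigma s(1-s)$ has a positive maximum on $E$. Let
\[
q=h(s)+\sigma s(1-s)-Nt^2+\Lambda t .
\]
Fix $N$ so large that $D^2q-b$ is negative definite near $E$; this does not depend on $\Lambda$.

As $\Lambda\to\infty$, the maximum points of $u-q$ on $\Delta$ approach $E$, and the maximum is positive. If such a point is a vertex, it is an endpoint of $E$, where $q=0$ and hence $u>0$. In all cases \eqref{weak} is contradicted. Thus $u_+\le h$ on $E$. In the same way $u_-\le-h$, so $w=0$ on $E$.
\end{proof}

\subsection{Proof of Theorem \ref{analytic}}
Since $\ell\not\equiv0$, the next proposition gives the desired contradiction.

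\begin{prop}
Let $b$ be a polynomial symmetric tensor on $\R^2$, with $\ell$ defined from $b$ as above. Let $u_\pm$ be bounded upper semicontinuous functions on $\Delta$ satisfying the conclusions of Lemma \ref{heights}, with $w=u_++u_-\ge0$. Then $\ell\equiv0$.
\end{prop}

\begin{proof}
By (i), the functions $u_\pm$ are semiconcave in $\Delta^\circ$, and
\[
\mu_\pm=\pm b-D^2u_\pm
\]
are positive semidefinite matrix valued measures there. The function $w$ is concave. It is continuous on $\Delta$, because it is upper semicontinuous, nonnegative and zero on $\partial\Delta$.

If $w\equiv0$, then $\mu_++\mu_-=0$. This gives $b=D^2u_+$, and so $\ell\equiv0$. We therefore assume that $Z=\{x:\ell_x=0\}$ is a proper algebraic subset of $\R^2$, and prove that $w\equiv0$.

\smallskip
\emph{Step 1. The kernel of $\ell$ is tangent to a pencil of lines.}
Work locally in $\Delta^\circ\setminus Z$, and let $v$ be a smooth unit vector field spanning $\ker\ell$. By (ii), $u_\pm$ is a viscosity subsolution of the linear equation $D^2u(v,v)=\pm b(v,v)$.

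A continuous viscosity subsolution of a linear degenerate elliptic equation with smooth coefficients is a subsolution in the sense of distributions \cite{Ishii}. Hence $\mu_\pm(v,v)\le0$. As $\mu_\pm$ is positive semidefinite, we conclude that
\begin{equation}\label{kernel}
\mu_\pm(v,\cdot)=0\qquad\text{on }\Delta^\circ\setminus Z .
\end{equation}

Thus $\cof\mu_+=m\,v\otimes v$ for a measure $m\ge0$. The cofactor matrix of a Hessian is divergence free, so
\[
\dv(mv)\,v+m\,D_vv=\dv\cof b=(\ell_2,-\ell_1).
\]
The right side is a nowhere vanishing multiple of $v$, and $D_vv\perp v$. The component along $v$ shows that $m$ has full support. The other component then gives $D_vv=0$.

So the integral curves of $\ker\ell$ in $\Delta^\circ\setminus Z$ are segments. Since $\ell$ is polynomial, it annihilates the direction of the whole line containing each of them. We get infinitely many such lines, and two of them can meet only in $Z$.

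Fix one of these lines. It is not contained in $Z$, so the others meet it in finitely many points of the projective plane. Hence infinitely many of the lines pass through a single point $o$, possibly at infinity. The polynomial $\ell_x(x-o)$, or $\ell_x(o)$ when $o$ is a direction, vanishes on all of them. So it vanishes identically. We call the lines through $o$ the \emph{pencil}.

\smallskip
\emph{Step 2. Projective charts.}
Regard $\R^2$ as an affine plane in $\R^3$ not through the origin, and regard $o$ as a nonzero vector of $\R^3$. Extend $u_\pm$ and $w$ to the cone over $\Delta$ as homogeneous functions of degree $1$. Extend $b$ as a tensor which is homogeneous of degree $-1$ and annihilates the radial direction, as the Hessians of these functions do.

Property (i), equation \eqref{kernel}, and the consequence \eqref{weak} of (ii) at interior points all keep their form on any other affine plane transverse to the rays. For \eqref{weak}, normalize $q(x_0)=u(x_0)$ before extending $q$.

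Equation \eqref{kernel} becomes $\mu_\pm(o,\cdot)=0$. Consequently $\partial_ow$ is locally constant off $Z$. The semialgebraic set $\Delta^\circ\setminus Z$ has finitely many components, so
\begin{equation}\label{finite}
\partial_ow\text{ takes only finitely many values off }Z .
\end{equation}

\smallskip
\emph{Step 3. Corners propagate along straight lines.}
Let $u=u_+$; the case of $u_-$ is identical. Let $\Sigma$ be the set of points of $\Delta^\circ\setminus\{o\}$ at which the restriction of $u$ to the line of the pencil has a corner. We claim that $\Sigma$ is closed in $\Delta^\circ\setminus\{o\}$. We also claim that, near each of its points, $\Sigma$ is a finite union of open segments through that point, all transverse to the pencil.

Near a point of $\Delta^\circ\setminus\{o\}$ choose a projective chart $(s,t)$, centred at that point, in which $o=\partial_s$. Work in a small open box. By \eqref{kernel}, $b(\partial_s,\cdot)=d(\partial_su)$ off $Z$. So the smooth form $b(\partial_s,\cdot)$ is closed, and there is a smooth function $H$ with $D^2H(\partial_s,\cdot)=b(\partial_s,\cdot)$.

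Replace $u$ by $u-H$ and $b$ by $b-D^2H$. Now $b=\rho\,dt^2$ for a smooth function $\rho$, and $u$ is concave in $s$. Off $Z$, the derivative $\partial_su$ takes values in a finite set $S$. So $u(\cdot,t)$ is piecewise affine with slopes in $S$ for all but finitely many $t$. By continuity this holds for every $t$.

For a bounded component $I$ of $\R\setminus S$, let $\Sigma_I$ be the set of points $(s,t)$ such that $s$ maximizes $u(\cdot,t)-c\,s$ for every $c\in I$. These finitely many sets are closed in the box, and their union is the part of $\Sigma$ in the box.

Suppose that $(0,0)\in\Sigma_I$, and let $c\in I$. For small $t$, the function $u(\cdot,t)-c\,s$ has a unique maximum point $\kappa(t)$. It is continuous in $t$ and independent of $c\in I$. Near the origin, $\Sigma_I$ is the graph of $\kappa$. Put
\[
g_c(t)=u(\kappa(t),t)-c\,\kappa(t),\qquad \bar\rho(t)=\rho(\kappa(t),t).
\]
We show that $g_c''=\bar\rho$.

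First apply (i) to the segment joining the two points $(\kappa(t\pm h),t\pm h)$. Its midpoint has second coordinate $t$, so
\[
g_c(t+h)+g_c(t-h)-2g_c(t)\le h^2\bigl(\bar\rho(t)+o(1)\bigr).
\]
Thus $g_c$ minus a second primitive of $\bar\rho$ is concave.

If this difference were not convex, there would be a point $t_0$ and a quadratic polynomial $q_0$ with $q_0''<\bar\rho(t_0)$ such that $g_c-q_0$ has a strict local maximum at $t_0$. Then $u-cs-q_0(t)$ has a strict local maximum at $(\kappa(t_0),t_0)$. For small $\sigma>0$ and $q=cs+q_0(t)-\sigma s^2$, the function $u-q$ has a local maximum nearby. At that point
\[
D^2q-b=-2\sigma\,ds^2+(q_0''-\rho)\,dt^2
\]
is negative definite, contrary to \eqref{weak}.

Hence $g_c''=\bar\rho$ for all $c\in I$. Since $g_c-g_{c'}=(c'-c)\kappa$, the function $\kappa$ is affine. This proves both claims.

\smallskip
\emph{Step 4. There are no corners.}
Suppose that $\Sigma\ne\emptyset$. By Step 3, a segment in $\Sigma$ can be prolonged within $\Sigma$ until it reaches $\partial\Delta$. So $\Sigma$ contains $\mathcal L\cap\Delta^\circ$ for some line $\mathcal L$ which meets $\Delta^\circ$ and does not pass through $o$. This chord is not an edge, so one of its endpoints $x_1$ is interior to an edge of $\Delta$. Let $e$ be the direction of that edge. Let $\omega$ be a linear form on $\R^3$ defining $\mathcal L$. Then $\omega(o)\ne0$ and $\omega(e)\ne0$.

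Both summands of $w$ are semiconcave, so their corners cannot cancel. Hence $\partial_ow$ jumps at every point of $\mathcal L\cap\Delta^\circ$. By \eqref{finite}, at all but finitely many of these points the jump is at least a fixed number $c_0>0$.

Let $x$ be such a point at which $w|_{\mathcal L}$ is differentiable. The homogeneous concave function $w$ has supergradients $\xi,\xi'$ at $x$ with $\xi(o)-\xi'(o)\ge c_0$. They agree on the plane $\ker\omega$, so $\xi-\xi'$ is a multiple of $\omega$. Therefore
\[
|\xi(e)-\xi'(e)|\ge c_0\,|\omega(e)/\omega(o)|>0 .
\]

On the other hand, for a fixed small $r$ and for $x$ close to $x_1$,
\[
0\le w(x\pm re)\le w(x)\pm r\,\xi(e).
\]
Thus $|\xi(e)|\le w(x)/r$, and likewise for $\xi'$. Since $w(x)\to0$ as $x\to x_1$, this is a contradiction. So neither $u_+$ nor $u_-$ has corners along the pencil in $\Delta^\circ\setminus\{o\}$.

\smallskip
\emph{Step 5. Conclusion.}
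By Steps 2 and 4, $w$ is affine on every segment of the pencil in $\Delta^\circ\setminus\{o\}$. This holds first on the lines not contained in $Z$, and then on all of them by continuity. If $o\notin\Delta^\circ$, it follows from $w|_{\partial\Delta}=0$ that $w\equiv0$.

If $o\in\Delta^\circ$ and $w\not\equiv0$, the graph of $w$ is a pyramid over $\Delta$ with apex above $o$. The superdifferential of $w$ at $o$ is then a nondegenerate triangle. It is also the sum of the superdifferentials of $u_+$ and $u_-$ at $o$.

Each of these two convex sets has empty interior. Indeed, if $\xi$ were an interior point of the superdifferential of $u_\pm$, then $u_\pm-q$ would have a local maximum at $o$ for $q=\xi(x-o)-N|x-o|^2$ and every $N$, contrary to (ii). So both sets are segments or points, and their sum is centrally symmetric. A nondegenerate triangle is not. Hence $w\equiv0$.
\end{proof}

\section{Proof of Theorem \ref{size}}

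Two vectors $v,v'\in T_pM$ are dependent or span a curvature invariant plane if and only if
\[
R(v,v')v\wedge v\wedge v'=0\qquad\text{and}\qquad R(v,v')v'\wedge v\wedge v'=0 .
\]
By the argument in the proof of Theorem \ref{main}, these polynomial equations do not hold identically.

Let $\mathcal N\subset(T_pM)^k$ be the set of tuples in which some three points are collinear or span an affine plane with curvature invariant direction. It is a proper algebraic subset, so it has measure zero. For a tuple outside $\mathcal N$, the Euclidean hull has a two-dimensional face. Every such face is parallel to the plane spanned by three of the points. So Theorem \ref{obstruction} applies to the tuple.

Given $\sigma>0$, choose a compact set $\mathcal K\subset B(0,1)^k\setminus\mathcal N$ of relative measure at least $1-\sigma$. By Theorem \ref{obstruction} and compactness, there is $\eps_0>0$ such that $\conv\exp_p(\eps Q)$ is not closed for any $Q\in\mathcal K$ and $\eps<\eps_0$. The Jacobian of $\exp_p$ tends to $1$ uniformly on $B(0,\eps)$. So the upper limit of the proportion in the statement is at most $\sigma$, and $\sigma$ was arbitrary. \qed

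\end{document}
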